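\documentclass{amsart}
\usepackage[margin={100pt,100pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
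\title{Sharp Allard-Type Regularity for Varifolds with Prescribed Contact Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an integral $n$-varifold with bounded mean curvature and prescribed contact angle $\theta$ in a $C^2$ domain of $\R^{n+1}$. We show that $V$ has locally bounded first variation, and that its lower density is at least $\frac12$ at every boundary point $X$ of its support. If equality holds and $\theta(X)\notin\{\frac\pi6,\frac{5\pi}6\}$, then $V$ is a $C^{1,\gamma}$ hypersurface with boundary near $X$ for every $\gamma<1$. At the two excluded angles this is false. If $\frac\pi6<\theta(X)<\frac{5\pi}6$, lower density at most $\frac12+\varepsilon$ is enough, in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

A liquid at rest in a container is a critical point of the Gauss free energy. When its free surface is smooth, the surface has prescribed mean curvature and, by Young's law, meets the wall at a prescribed angle. The boundary regularity of minimizers is due to Taylor \cite{Tay} and De Philippis--Maggi \cite{DM}, and a theory for stable hypersurfaces was recently developed by Wang--Zhang \cite{WZ}. General critical points, such as those produced by min-max \cite{LZZ,DD}, are at first only varifolds. This paper determines when such a varifold is regular at a boundary point of least density.

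Let $\Omega\subset\R^{n+1}$, $n\ge2$, be a closed domain with $C^2$ boundary, and let $\theta:\partial\Omega\to(0,\pi)$ be $C^1$. Following Kagaya--Tonegawa \cite{KT}, we say that an integral $n$-varifold $V$ in $\Omega$ has \emph{prescribed contact angle $\theta$} if there are a measurable set $U\subset\partial\Omega$ and a bounded vector field $\boldsymbol H$ with
\begin{equation}\label{eq:def}
\delta V(\varphi)-\delta|U|(\cos\theta\,\varphi)=\int\langle\boldsymbol H,\varphi\rangle\,d\|V\|
\end{equation}
for all compactly supported $C^1$ fields $\varphi$ tangent to $\partial\Omega$. We allow $V$ to have mass on $\partial\Omega$, and we do not assume that $\delta V$ is a measure. A point $X\in\spt V\cap\partial\Omega$ is \emph{regular} if, near $X$, $V$ is a multiplicity-one hypersurface with boundary in $\partial\Omega$, of class $C^{1,\gamma}$ for every $\gamma<1$, which meets $\partial\Omega$ at the angle $\theta$ or $\frac\pi2$ for a suitable choice of normal. We write $\Theta_*(X)$ and $\Theta^*(X)$ for the lower and upper limits of $\|V\|(B_\rho(X))/\omega_n\rho^n$ as $\rho\to0$.

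The case $\theta\equiv\frac\pi2$ was treated by Gr\"uter--Jost \cite{GJ}. For general $\theta$, G.~Wang \cite[Theorems 1.1 and 1.3]{Wang} stated two results for varifolds of bounded first variation. The first says that a multiplicity-one tangent half-hyperplane implies regularity. The second says that $\Theta_*(X)\le\frac12+\varepsilon$ implies regularity when $n=2$ or $\theta$ is close to $\frac\pi2$. Independently, De Masi--Edelen--Gasparetto--Li \cite{DEGL} proved regularity near a half-hyperplane that meets the wall at the angle $\theta\ne\frac\pi2$.

Condition \eqref{eq:def} also admits half-hyperplanes \emph{orthogonal} to the wall, whatever $\theta$ is. This case is left open in \cite[Remarks 1.14 and 1.20]{DEGL}, and the proof in \cite{Wang} reduces it to a theorem that assumes $\theta$ close to $\frac\pi2$. The statement of \cite[Theorem 1.1]{Wang} in fact needs an exception. Our first theorem shows that exactly two angles must be excluded.

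\begin{theorem}\label{thm:main}
Suppose $V$ has prescribed contact angle $\theta$, and let $X\in\spt V\cap\partial\Omega$.
\begin{enumerate}[\normalfont(a)]
\item $V$ has locally bounded first variation in $\R^{n+1}$, and $\Theta_*(X)\ge\frac12$. Equality holds if and only if $V$ has a multiplicity-one tangent half-hyperplane at $X$.
\item If $\Theta_*(X)=\frac12$ and $\theta(X)\notin\{\frac\pi6,\frac{5\pi}6\}$, then $X$ is regular.
\item For $\theta\equiv\frac\pi6$ and for $\theta\equiv\frac{5\pi}6$, assertion {\rm(b)} fails in every dimension $n\ge2$.
\end{enumerate}
\end{theorem}

The second theorem removes the restriction on the dimension from the density criterion, and finds the largest interval of angles around $\frac\pi2$ on which it holds.

\begin{theorem}\label{thm:gap}
Suppose $V$ has prescribed contact angle $\theta$, $X\in\spt V\cap\partial\Omega$, and $\theta(X)\in[\Lambda_0,\pi-\Lambda_0]$ with $\Lambda_0>0$. In each of the following cases there is $\varepsilon>0$ such that $\Theta_*(X)\le\frac12+\varepsilon$ implies that $X$ is regular.
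\begin{enumerate}[\normalfont(a)]
\item $\Lambda_0>\frac\pi6$. Here $\varepsilon=\varepsilon(n,\Lambda_0)$.
\item $V=|\partial^*E\setminus\partial\Omega|$ and $U=\partial^*E\cap\partial\Omega$ for a set $E\subset\Omega$ of finite perimeter. Here $\Lambda_0$ is arbitrary and $\varepsilon=\varepsilon(n,\Lambda_0)$.
\item $n=2$ and $\theta(X)\notin\{\frac\pi6,\frac{5\pi}6\}$. Here $\varepsilon$ depends on $\theta(X)$.
\end{enumerate}
\end{theorem}

Let $\Theta(X)$ be the density of the signed measure $\|V\|-\cos\theta\,\Hn\llcorner U$. In \cite[Remark 1.20]{DEGL} it is conjectured that $\mathcal H^{n-1}$-almost every boundary point with $\Theta(X)+(\cos\theta(X))_+<1$ is regular. We obtain a stronger conclusion.

\begin{corollary}\label{cor:dim}
The singular points $X\in\spt V\cap\partial\Omega$ with $\Theta(X)+(\cos\theta(X))_+<1$ form a set of Hausdorff dimension at most $n-2$. So do those with $\Theta^*(X)<1$ and $\theta(X)\notin\{\frac\pi6,\frac{5\pi}6\}$.
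\end{corollary}

The exceptional angles come from triple junctions. This mechanism was observed in \cite[Remark 1.20]{DEGL}, with a perturbed metric and a variable angle. The following example is Euclidean and has constant angle.

\begin{example}\label{ex}
Write points as $(x,z)\in\R^n\times\R$, and let $\Omega$ agree with $\{x_1\ge0\}$ in a large ball. Let $V$ be the part in $\Omega$ of the standard double bubble
\[
\{|x-\sqrt3e_1|^2+(|z|-1)^2=4\}\ \cup\ \{z=0,\ |x-\sqrt3e_1|\le\sqrt3\}.
\]
The three sheets meet at $120^\circ$ along a sphere through the origin. The two spherical sheets meet the wall along two tangent unit spheres. Thus \eqref{eq:def} holds with $\theta\equiv\frac{5\pi}6$ and $U$ the union of the two unit balls, or with $\theta\equiv\frac\pi6$ and $U$ its complement. The first variation is bounded. On the spherical sheets $2\sqrt3x_1+2|z|=|(x,z)|^2$, so they have area $O(\rho^{n+1})$ in $B_\rho$. Hence the tangent cone at the origin is $\{z=0,x_1\ge0\}$ with multiplicity one, while triple junctions accumulate at the origin.
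\end{example}

This proves Theorem \ref{thm:main}(c) and shows that the bound on $\Lambda_0$ in Theorem \ref{thm:gap}(a) is sharp. We do not know whether, for general $V$, $n\ge3$ and a fixed angle below $\frac\pi6$, the value $\frac12$ in Theorem \ref{thm:main}(b) can be replaced by $\frac12+\varepsilon$. Our proofs apply in smooth Riemannian manifolds, by isometric embedding, but we do not treat the merely $C^1$ metrics allowed in \cite{Wang,DEGL}.

Let us describe the proofs. The monotonicity formula controls the capillary energy, not the area, and gives sharp lower bounds only for the energy (see \cite{Zhu}). We bound the area of a cone by using the superharmonicity of the distance to its support. For $n=2$, a bound of this kind for triple-junction networks appears in \cite[Appendix B]{Wang}, and related rigidity in hemispheres is studied in \cite{NZ}.

Near an orthogonal half-hyperplane, $V$ might carry small wetted feet at many scales, as in Example \ref{ex}. Except at the two special angles, such feet cannot be invariant along the edge. A first variation identity modelled on that of Simon \cite{Sim93} therefore controls their size. We apply this identity relative to a solution of the prescribed mean curvature equation rather than relative to a plane. The outcome is a superlinear inequality for the size of the feet, and a De Giorgi iteration shows that they are absent. For Theorem \ref{thm:gap} we also show that the contact line has length at least twice that of the edge. Since it carries vertical flux $\sin\theta$ per unit length and the total flux is one, this is impossible when $\sin\theta>\frac12$.

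The paper is organized as follows. Section \ref{sec:main} fixes the notation and gives the precise form of the main theorem. Section \ref{sec:comp} proves the first variation bound and compactness, and Section \ref{sec:cones} proves the density bound for cones. Sections \ref{sec:excess} and \ref{sec:vanish} treat orthogonal half-hyperplanes, and Section \ref{sec:free} treats angles close to $\frac\pi2$. Section \ref{sec:contact} contains the estimate for the contact line. The main results are proved in Section \ref{sec:proofs}. An elementary fact about planar networks is placed in the appendix.

\section{Main Theorem}\label{sec:main}

\subsection{Basic Notation}
We follow \cite{Sim83} for varifolds, and use the following notation.
\begin{itemize}
\item $X=(x,z)$ with $x=(x_1,y)\in\R\times\R^{n-1}$ and $z\in\R$.
\item $\mathbb H=\{x_1\ge0\}$, $\Pi=\partial\mathbb H$, and $P=\mathbb H\cap\{z=0\}$.
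\item $B_r$ denotes a ball in $\R^{n+1}$, and $D_r$ a ball in the $x$-space $\R^n$.
\item $\nu=(\nu_x,\nu_z)$, with $\nu_x=(\nu_1,\nu_y)$, is a Euclidean unit normal to the tangent plane $S$ of $V$.
\item A vector field is \emph{tangential} if it is tangent to $\Pi$ along $\Pi$.
\end{itemize}

\subsection{$\mu$-stationary quadruples}
Let $\psi$ be a $C^2$ chart of $\partial\Omega$, $N$ the inner normal, and $\rho_t$ a mollifier. The map $\Psi(x_1,X')=\psi(X')+x_1(\rho_{x_1}*N)(X')$ is $C^2$, and $\partial_1\Psi=N$ on $\Pi$. After scaling we are in the following setting, in which $c=\cos\theta$ and $\mu R$ is always small.

\begin{definition}
A quadruple $\cV=(V,U,c,g)$ is \emph{$\mu$-stationary in $B_R$} if
\begin{enumerate}[\normalfont(a)]
\item $g$ is induced by a $C^2$ embedding $\Psi$ of $B_R\cap\mathbb H$ into a Euclidean space, $|D^2\Psi|\le\mu$, $g_{ij}(0)=\delta_{ij}$, and $g_{1j}=\delta_{1j}$ on $\Pi$;
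\item $c\in C^1(\Pi)$, $\sup|c|<1$ and $|Dc|\le\mu$;
\item $V$ is an integral varifold in $B_R\cap\mathbb H$, $U\subset\Pi$ is measurable, and \eqref{eq:def} holds in the metric $g$ with $\cos\theta=c$ and $|\boldsymbol H|\le\mu$.
\end{enumerate}
We call $\cV$ \emph{stationary} if $\mu=0$.
\end{definition}

Replacing $(U,c)$ by $(\Pi\setminus U,-c)$ preserves the definition. We call this \emph{flipping}. For $Z\in\Pi$, the quadruple $\cV_{Z,r}$ is obtained by translating $Z$ to the origin, normalizing $g(Z)$ by a linear map of $\Pi$ close to the identity, and dilating by $1/r$. It is $C\mu r$-stationary, and $\mu r$-stationary if $Z=0$.

We apply the classical theory to $\Psi_\#V$. Specifically, we use Allard's compactness theorem, isoperimetric inequality and interior regularity theorem \cite{All72}, and the perpendicularity of the mean curvature \cite[Chapter 5]{Bra}. For tangential $\varphi$ we have
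\begin{equation}\label{eq:fv}
\Big|\int\dv_S\varphi\,dV-\int_Uc\,\dv_\Pi\varphi\Big|\le C\mu\int\big(|\varphi|+|X||D\varphi|\big)\,d(\|V\|+\Hn\llcorner U),
\end{equation}
and the terms involving $U$ can be dropped if $\varphi=0$ on $\Pi$.

Let $\Theta(Z,r)$ be the value of $\omega_n^{-1}(\|V\|(B_1)-\int_{U\cap B_1}c)$ for the quadruple $\cV_{Z,r}$. Radial fields in \eqref{eq:fv} give the monotonicity formula of \cite{KT,Wang,DEGL}. Under a bound on the total mass, it says that $\|V\|(B_r(Z))\le Cr^n$ and
\begin{equation}\label{eq:mono}
\Theta(0,r)-\Theta(0,s)=\frac1{\omega_n}\int_{B_r\setminus B_s}\frac{(X\cdot\nu)^2}{|X|^{n+2}}\,dV+O(\mu r),\qquad s<r.
\end{equation}
Hence $\Theta(Z)=\lim_{r\to0}\Theta(Z,r)$ exists and is upper semicontinuous. If $\cV$ is stationary and $c1_U$ is constant, the union of $V$ with its reflection in $\Pi$ is a stationary integral varifold.

\subsection{Main Results}
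Suppose $\cV$ is stationary, $c\ne0$, and $V$ is a multiplicity-one half-hyperplane transverse to $\Pi$. Then $1_U$ is constant on each side of the edge, and there are two possibilities. The cone is \emph{capillary} if $U$ is one side and $V$ makes the angle $\arccos c$ with $U$. It is \emph{orthogonal} if $U\in\{\emptyset,\Pi\}$ and $V\perp\Pi$. We call it \emph{exceptional} if it is orthogonal and, after flipping so that $U=\emptyset$, we have $c=\frac{\sqrt3}2$.

\begin{theorem}\label{thm:precise}
Let $\cV$ be $\mu$-stationary. If some tangent cone at the origin is a multiplicity-one half-hyperplane and is not exceptional, then the origin is regular.
\end{theorem}

For capillary cones we use the following result. Convergence of quadruples is defined in Corollary \ref{cor:comp}.

\begin{theorem}[{\cite[Theorem 1.15 and Remark 1.12]{DEGL}}]\label{thm:DEGL}
Let $\cV_k$ be $\mu_k$-stationary in $B_1$ with $\mu_k\to0$, and suppose $\cV_k$ converges to a capillary cone with $c\neq0$. Then, for large $k$, all points of $\spt V_k\cap\Pi$ in a fixed ball about the origin are regular.
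\end{theorem}

In \cite{DEGL} it is assumed that $\|V_k\|(\Pi)=0$. Near the origin this is automatic. Indeed, flip so that $c<0$. The limit has $\Theta(0)=\frac{1+|c|}2<1$, so \eqref{eq:mono} gives $\Theta<1$ for $\cV_k$ in a fixed ball. On the other hand, $\Theta\ge1$ at $\|V_k\|$-almost every point of $\Pi$.

\section{First variation and compactness}\label{sec:comp}

In this section constants depend on $n$, on a bound for the mass, and on $1-\sup|c|$. In \cite[Theorem 1.6]{DEGL} the first variation is bounded under a density restriction. We remove the restriction by an argument in the spirit of Allard's strong constancy lemma \cite{All86}.

\begin{lemma}\label{lem:const}
Let $\cV$ be $\mu$-stationary in $B_8$. If both $U$ and $\Pi\setminus U$ have measure at least $\beta>0$ in $B_1$, then
\[
|c(0)|\le C(\beta)\,t,\qquad\text{where } t=\mu+\int_{B_8}(1-\nu_1^2)\,dV .
\]
\end{lemma}

\begin{proof}
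We may assume that $t$ is small. By interior compactness, $\spt V$ is then close in $B_7\cap\{x_1>\frac14\}$ to a bounded number of planes parallel to $\Pi$. So there is an interval $I\subset(\frac12,1)$ with $\spt V\cap B_6\cap\{x_1\in I\}=\emptyset$. Let $N:\Pi\to\mathbb Z$ count, with multiplicity, the points of $V$ that lie over a given point and below $I$. Put $f=N-c(0)1_U$.

Test \eqref{eq:fv} with $\chi(x_1)\psi(y,z)$, where $\psi$ is a vector field on $\Pi$ supported in $B_4$, and $\chi$ falls from $1$ to $0$ inside $I$. The area formula and the inequality $1-|\nu_1|\le1-\nu_1^2$ give
\[
\Big|\int_\Pi f\dv\psi\Big|\le Ct\|\psi\|_{C^1}.
\]
By the Hahn--Banach theorem, $\nabla f=\dv\mathbf F+\mathbf g$ in $\Pi\cap B_4$, for measures $\mathbf F,\mathbf g$ of mass at most $Ct$. Mollify this identity and put $f_1=\Delta^{-1}\dv(\dv\mathbf F+\mathbf g)$. The weak $(1,1)$ estimate for singular integrals gives $\Hn(\{|f_1|>\lambda\}\cap B_1)\le Ct/\lambda$. The function $f-f_1$ is harmonic in $B_3$. Testing its gradient against radial bumps gives $|\nabla(f-f_1)|\le Ct$ in $B_1$.

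Removing the mollification, we find that $f$ is within $Ct/\beta$ of a constant outside a subset of $B_1$ of measure $\beta/2$. Comparing a point of $U$ with a point of its complement, we obtain $\dist(c(0),\mathbb Z)\le Ct/\beta$. Since $\sup|c|<1$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:fv}
Let $\cV$ be $\mu$-stationary in $B_2$. There is a Radon measure $\sigma$ on $\Pi$ such that, in $B_1$,
\[
\int\zeta\,d\sigma\le C\int(|D\zeta|+\mu|\zeta|)\,d\|V\|\qquad\text{for all }\zeta\in C^1_c,
\]
\[
|D(c1_U)|\le C\sigma+C\mu\Hn\llcorner\Pi,\qquad|\delta^gV|\le C\sigma+C\mu\|V\|.
\]
Moreover $\|V\|(B_r(X))\ge r^n/C$ for $X\in\spt V\cap B_{1/2}$ and $r\le\frac12$. If $\mu=0$, then $\int\zeta\,d\sigma=-\delta V(\zeta e_1)$.
\end{proposition}

\begin{proof}
Put $\sigma_r=r^{-1}|\nabla^g_Sx_1|^2\,\|V\|_g\llcorner\{x_1<r\}$. Testing with $\zeta\min\{x_1/r,1\}\nabla^gx_1$ shows that $\sigma_r$ converges to a measure $\sigma$ as $r\to0$. This measure satisfies the first estimate, and
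\begin{equation}\label{eq:normal}
\Big|\delta^gV(\zeta\nabla^gx_1)+\int\zeta\,d\sigma\Big|\le C\mu\int|\zeta|\,d\|V\|.
\end{equation}

Divide $\Pi$ into cubes $Q$ of side $r$ with centers $Z_Q$. Let $f_r=c(Z_Q)$ on $Q$ if $U$ fills at least half of $Q$, and $f_r=0$ on $Q$ otherwise. Then $f_r\to c1_U$ in $L^1_{\rm loc}$. For adjacent cubes $Q,Q'$, Lemma \ref{lem:const}, applied to $\cV_{Z_Q,3\sqrt nr}$, gives
\[
r^{n-1}|f_r(Q)-f_r(Q')|\le C\sigma_{Cr}(B_{Cr}(Z_Q))+C\mu r^n .
\]
Summing and letting $r\to0$ proves the estimate for $D(c1_U)$.

The approximate gradient of $c1_U$ is $1_UDc$. Hence $D(c1_U)-1_UDc$ is the singular part of $D(c1_U)$, and is bounded by $C\sigma$. By \eqref{eq:def}, this bounds $\delta^gV$ on tangential fields. Together with \eqref{eq:normal}, it proves the estimate for $\delta^gV$.

Finally let $m(r)=\|V\|(B_r(X))$. The first estimate gives $\sigma(B_r(X))\le C(m'+\mu m)$ for almost every $r$. The isoperimetric inequality then gives $m^{(n-1)/n}\le C(m'+\mu m)$, which integrates to the lower bound.
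\end{proof}

Allard's compactness theorem and compactness in $BV$ now give the following.

\begin{corollary}\label{cor:comp}
Let $\cV_k$ be $\mu_k$-stationary with locally bounded mass, $\mu_k\to0$, and $c_k(0)\to c\in(-1,1)$. Then a subsequence converges to a stationary quadruple $\cV$. This means that $V_k\to V$ as varifolds, $\spt V_k\to\spt V$ locally in Hausdorff distance, and $c_k1_{U_k}\to c1_U$ in $L^1_{\rm loc}$.
\end{corollary}

In particular, tangent cones exist at every $Z\in\spt V\cap\Pi$ and are nonzero. For each of them, \eqref{eq:mono} shows in the usual way that the measure $\|V\|-c\Hn\llcorner U$ is homogeneous. Since $V$ is integral and $|c|<1$, this measure determines $V$, and also $U$ when $c\ne0$. So these are cones. In the same way, translation invariance of the measure passes to $V$ and $U$.

\section{Density of cones}\label{sec:cones}

The next lemma is a known consequence of the maximum principle; compare \cite{Ilm}.

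\begin{lemma}\label{lem:dist}
Let $V$ be a stationary $n$-varifold in $\{x_1>0\}$, and let $d$ be the distance to its support. Then $d$ is superharmonic in $O=\{0<d<x_1\}$. The same holds locally.
\end{lemma}

\begin{proof}
Let a smooth function $\psi$ touch $d$ from below at $X\in O$, and let $Y$ be a nearest point of the closure of the support. Then $Y$ lies in $\{x_1>0\}$. Since $d$ is semiconcave near $X$, we have $\nabla\psi(X)=e:=(X-Y)/|X-Y|$. Since $d$ is affine on the segment from $Y$ to $X$, we have $\partial_e^2\psi(X)\le0$. The restriction of $\psi(\,\cdot+X-Y)$ to $\spt V$ has a local maximum at $Y$. A stationary varifold inside a domain cannot touch its boundary at a strictly mean convex point \cite{Whi10}. So the trace of $D^2\psi(X)$ on $e^\perp$ is nonpositive. Thus $\Delta\psi(X)\le0$.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $V$ be a nonzero stationary integral $n$-varifold in $\{x_1>0\}$ that is invariant under dilations. Then $\|V\|(B_1)\ge\frac12\omega_n$, with equality only for a multiplicity-one half-hyperplane.
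\end{theorem}

\begin{proof}
We may assume that $\|V\|(B_1)<\infty$. Let $\Sigma=\spt V\subset\{x_1>0\}$, let $\mathfrak p=-\Delta d\ge0$ on $O$, and put $s=d/x_1$. In $O$ we have
\begin{equation}\label{eq:ds}
\nabla d\cdot\nabla s=\frac{1-s\,\partial_1d}{x_1}\ge\frac{|\partial_1d-s|}{x_1}=|\partial_1s|,\qquad\nabla d\cdot\nabla(|X|^2-d^2)=0 .
\end{equation}
The second identity holds because $d$ is homogeneous. Since $V$ is a nonzero cone, $d(e_1)<1$. Fix $0<\epsilon<\lambda<\lambda'<1$ with $\lambda>d(e_1)$. The interior monotonicity formula and a covering argument give, for $t\le\lambda'$ and $h\le R$,
\begin{equation}\label{eq:tube}
\frac1t\int_{B_R\cap\{s<t,\ x_1<h\}}\frac{dX}{x_1}\le C(n,\lambda')\,\|V\|(B_{4R}\cap\{0<x_1<4h\}).
\end{equation}
The right side tends to $0$ with $h$.

Let $\chi$ be the piecewise linear function with $\chi(0)=0$, $\chi=1$ on $[\epsilon,\lambda]$, and $\chi=0$ on $[\lambda',\infty)$. Let $\phi\ge0$ be smooth, nonincreasing, and zero for large arguments. Test $\mathfrak p$ with $\chi(s)\phi(|X|^2-d^2)$. This function has bounded support, and by \eqref{eq:tube} a cutoff near $\Pi$ produces no error in the limit. By \eqref{eq:ds},
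\[
\frac1\epsilon\int_{\{s<\epsilon\}}\phi\,\frac{1-s\,\partial_1d}{x_1}\ \ge\ \int_O\chi\phi\,d\mathfrak p+\int_{\{\lambda<s<\lambda'\}}\phi\,|\partial_1\chi(s)| .
\]
The set $\Sigma$ is rectifiable and has local lower density bounds, so its Minkowski content is $\Hn\llcorner\Sigma$ \cite[Theorem 2.104]{AFP}. With \eqref{eq:tube}, it follows that the left side tends to $2\int_\Sigma\phi(|X|^2)\,d\Hn$ as $\epsilon\to0$.

Consider the line $X=Z+x_1e_1$ over a point $Z\in\Pi$. For almost every $Z$, the measure $\|V\|$ has density zero at $Z$, which forces $\liminf_{x_1\to0}s\ge1$. As $x_1\to\infty$, $s$ tends to $d(e_1)<\lambda$. So $s$ crosses the interval $(\lambda,\lambda')$ on almost every line. Where $\lambda<s<1$, the bound $d\le x_1d(e_1)+|Z|$ gives $x_1\le|Z|/(\lambda-d(e_1))$. There
\[
|X|^2-d^2=|Z|^2+(1-s^2)x_1^2\le(1+o(1))|Z|^2\qquad\text{as }\lambda\to1 .
\]
Letting $\epsilon\to0$ and then $\lambda\to1$, we obtain
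\[
2\int_\Sigma\phi(|X|^2)\,d\Hn\ge\int_\Pi\phi(|Z|^2)\,dZ+\int_O\phi(|X|^2-d^2)\,d\mathfrak p .
\]
By homogeneity this gives $\|V\|(B_1)\ge\frac12\omega_n$.

If equality holds, then $\mathfrak p=0$. A harmonic function with $|\nabla d|=1$ is locally affine, since $|D^2d|^2=\frac12\Delta|\nabla d|^2$. So $d=e\cdot X$ on a component of $O$, for some unit vector $e$. This component is open and relatively closed in the convex set $\{0<e\cdot X<x_1\}$, and hence equal to it. Therefore $\Sigma$ contains the half-hyperplane $\{e\cdot X=0,\ x_1>0\}$, which accounts for all the mass.
\end{proof}

\begin{corollary}\label{cor:cone}
Let $\cV$ be a stationary cone with $V\ne0$. Then $\|V\|(B_1)\ge\frac12\omega_n$. Equality holds only if $V$ is a multiplicity-one half-hyperplane transverse to $\Pi$.
\end{corollary}

\begin{proof}
If $\spt V\not\subset\Pi$, apply Theorem \ref{thm:cone}. Otherwise let $N$ be the multiplicity of $V$ on $\Pi$. Then $N-c1_U$ is constant. Since $|c|<1$, the integer $N$ is constant, and $\|V\|(B_1)\ge\omega_n$.
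\end{proof}

\section{Estimation of the excess}\label{sec:excess}

In this section and the next we fix $c_0\in(-1,1)\setminus\{\frac{\sqrt3}2\}$. Constants may depend on $n$ and $c_0$. For a $\mu$-stationary quadruple in $B_4$ we define
\[
\cE(\cV)=\mu+\int_{B_4}(z^2+|\nu_x|^2)\,dV+\int_{U\cap B_4}|c| .
\]

\begin{hypothesis}\label{hyp}
We say that $\cV$ satisfies the \emph{$(c_0,\varepsilon)$-hypothesis} if
\begin{enumerate}[\normalfont(a)]
\item $0\in\spt V$, $\|V\|(B_4)\le\frac34\omega_n4^n$ and $\cE(\cV)\le\varepsilon$;
\item $|c(0)-c_0|\le\varepsilon$, and $c(0)=0$ if $c_0=0$;
\item $\Theta(0)\ge\frac12$.
\end{enumerate}
\end{hypothesis}

By Corollary \ref{cor:comp}, conditions (a) and (b) force $V\to|P|$ as $\varepsilon\to0$. If $c_0\ne0$, then $1_U$ is constant on each component of $\Pi\setminus\spt V$, so $U$ is confined to a small neighborhood of $\{z=0\}$. We always ignore null subsets of $U$.

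Let $C_r(y)=D_r(0,y)\times(-1,1)$ and $\tau=|\nu_x|^2\|V\|+\Hn\llcorner U$. Given $\eta_0>0$, define for $|y|\le1$
\[
\ell(y)=\sup\big(\{0\}\cup\{r\le1:\tau(C_r(y))\ge\eta_0r^n\}\big).
\]
Note that $\ell\le C(\varepsilon/\eta_0)^{1/n}$.

\begin{lemma}\label{lem:struct}
Let $c_0\ne0$ and $\epsilon_1\in(0,\frac1{100}]$. There are $\eta_0,\beta>0$ and $K\ge2$ such that the following holds under Hypothesis \ref{hyp}{\rm(a),(b)} with $\varepsilon$ small. Let $|y|\le1$, $r>0$ and $\ell(y)\le r\le1$.
\begin{enumerate}[\normalfont(i)]
\item $\|V\|(C_r(y))\le\frac34\omega_nr^n$, and $(\spt V\cup U)\cap C_r(y)$ lies in a slab $\{|z-z_0|\le\epsilon_1r\}$.
\item In $C_r(y)\cap\{x_1>\epsilon_1r\}$, $V$ is the multiplicity-one graph of a $C^1$ function of $x$ with gradient at most $\epsilon_1$.
\item If $\ell=\ell(y)>0$, then $\int_{C_{K\ell}(y)}|\nu_y|^2\,dV\ge\beta\ell^n$.
\end{enumerate}
Moreover,
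\begin{equation}\label{eq:U}
\Hn(U\cap B_{1/4})\le C\int_{B_{1/2}}|\nu_y|^2\,dV .
\end{equation}
\end{lemma}

\begin{proof}
For $r\ge\frac12$, (i) and (ii) hold because $V$ is close to $|P|$. Suppose they hold for $2r$, and that $\tau(C_{2r}(y))\le\eta_0(2r)^n$. Rescale to $r=1$ and let $\eta_0,\varepsilon\to0$. Any limit has $\tau=0$, so it is a sum of half-hyperplanes parallel to $P$. By (i) and (ii) for $2r$, there is exactly one, with multiplicity one. Convergence of supports and Allard's theorem now give (i) and (ii) for $r$. Here $U$ lies in the new slab because $1_U$ is constant on each side of it and vanishes outside the old slab. This fixes $\eta_0$ and proves (i) and (ii) by induction.

Suppose (iii) fails for $K=j$, $\beta=1/j$ and $\varepsilon_j\to0$, where $\varepsilon_j$ is so small that $j\ell\le1$. Center the slab of (i) at scale $\ell$ and dilate by $1/\ell$. A subsequence converges to a stationary quadruple in $\mathbb H$ with $c=c_0$, $\nu_y=0$ and $\tau\ne0$. It satisfies (i) and (ii) for all $r\ge1$, in cylinders of infinite height. Testing with fields in the $y$-directions shows that it is invariant under translations in $y$. Its cross-section has bounded $U$ and is a single ray outside a bounded set. By Lemma \ref{lem:net} it has $\tau=0$, a contradiction.

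By (i), the part of $U$ over $\{\ell=0\}$ is null. Among the cylinders $C_{K\ell(y)}(y)$ with $|y|\le\frac14$, choose a disjoint family whose fivefold enlargements cover the others. Each enlargement has $U$-measure at most $C\ell^n$. So (iii) gives \eqref{eq:U}.
\end{proof}

\begin{proposition}\label{prop:decay}
If $\cV$ satisfies the $(c_0,\varepsilon)$-hypothesis with $\varepsilon$ small, then, after a rotation of $\Pi$ by an angle at most $C\sqrt\varepsilon$,
\[
\cE(\cV_{0,r})\le C\varepsilon r^{1/2}\qquad\text{for all }r\le1 .
\]
\end{proposition}

\begin{proof}
We first prove a version of the estimate of Simon \cite{Sim93}:
\begin{equation}\label{eq:simon}
\int_{B_{1/2}}\Big(|\nu_y|^2+\frac{(X\cdot\nu)^2}{|X|^{n+2}}\Big)dV\le C\mathcal F,
\end{equation}
where
\[
\mathcal F=\mu+\int_{B_2}\big(x_1|\nu_x|^2+|z||\nu_x|+z^2\big)\,dV+\int_{U\cap B_2}|c|z^2 .
\]
Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Let $\chi\ge0$ be smooth, supported in $(\frac12,\frac34)$, with integral $1$. Put
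\[
k(x)=\chi(x_1)\int_0^\infty\psi(|(t,y)|)\,dt,\qquad a=\psi(|x|)-k,\qquad\xi=\int_0^{x_1}a(t,y)\,dt .
\]
The field $\varphi=\xi e_1+az\,e_z$ is tangential and has compact support in $x$. A cutoff at $|z|\approx1$ matters only if $c_0=0$, and then costs $O(\mu)$. We have
\[
\dv_\Pi\varphi=a,\qquad\dv_S\varphi=a+a|\nu_y|^2+O(x_1|\nu_x|^2+|z||\nu_x|).
\]
So \eqref{eq:fv} gives $\int a\,d\|V\|-\int_Uca+\int a|\nu_y|^2\,dV\le C\mathcal F$. By \eqref{eq:mono} and $\Theta(0)\ge\frac12$,
\[
\int\psi(|X|)\,d\|V\|-\int_Uc\,\psi(|X|)\ge\int_P\psi+\frac1C\int_{B_{1/2}}\frac{(X\cdot\nu)^2}{|X|^{n+2}}\,dV-C\mu .
\]
Replacing $\psi(|X|)$ by $\psi(|x|)$ costs $C\mathcal F$. Over the support of $k$, $V$ is a graph, so $\int k\,d\|V\|\le\int_Pk+C\mathcal F$, and $\int_Pk=\int_P\psi$. Finally $a\ge0$ where $x_1\le\frac12$, and $a=1$ on $B_{1/2}$. This proves \eqref{eq:simon}.

Testing with $\zeta^2ze_z$, for a cutoff $\zeta$, gives
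\begin{equation}\label{eq:cacc}
\int_{B_{1/8}}|\nu_x|^2\,dV\le C\int_{B_{1/4}}z^2\,dV+C\int_{U\cap B_{1/4}}|c|+C\mu .
\end{equation}

Now let $\cV_j$ satisfy the hypothesis with $\varepsilon_j\to0$, and put $E_j^2=\cE(\cV_j)$, which we may assume positive. By Allard's theorem, $V_j$ is the graph of a function $u_j$ away from $\Pi$. A subsequence of $u_j/E_j$ converges in $C^1_{\rm loc}(D_3\cap\{x_1>0\})$ to a function $h$ with bounded $W^{1,2}$ norm. Test \eqref{eq:fv} with $\eta(x)e_z$. The region $\{x_1<t\}$ contributes at most $C\sqrt t\,E_j$ for large $j$, and the errors are $O(E_j^2)$. So $h$ is harmonic and satisfies the Neumann condition, and is therefore smooth up to $\{x_1=0\}$. By \eqref{eq:simon},
\[
\int_{D_{1/2}\cap\{x_1>0\}}\frac{(h-x\cdot\nabla h)^2}{|x|^{n+2}}<\infty,
\]
which forces $h(0)=0$. After a rotation of $\Pi$ by an angle at most $CE_j$, we may assume that $|h|\le C|x|^2$ and $|\nabla h|\le C|x|$ in $D_1$.

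The height does not concentrate near $\Pi$. Indeed, test with $\zeta z^2\min\{x_1/t,1\}e_1$, and use $\int\zeta z^2\nu_1^2\,dV_j=o(E_j^2)$. This gives
\[
\limsup_{j\to\infty}E_j^{-2}\int_{B_2\cap\{x_1<t\}}z^2\,dV_j\le Ct .
\]
By the Cauchy--Schwarz inequality, $|z||\nu_x|$ does not concentrate either, and clearly neither does $x_1|\nu_x|^2$. Fix a small $\lambda$. For $(\cV_j)_{0,\lambda}$, the last term of $\mathcal F$ is $o(E_j^2)$ if $c_0\ne0$, and is at most $C\lambda\mu_j$ if $c_0=0$. Hence $\mathcal F\le C\lambda E_j^2$ for this quadruple when $j$ is large.

Apply \eqref{eq:simon}, \eqref{eq:U} and \eqref{eq:cacc} to $(\cV_j)_{0,\lambda}$. When $c_0=0$, use $|c|\le C\lambda\mu_j$ in place of \eqref{eq:U}. We obtain $\cE((\cV_j)_{0,\lambda/32})\le C\lambda E_j^2$. Choose $\lambda'=\lambda/32$ with $C\lambda\le\sqrt{\lambda'}$. It follows that, for $\varepsilon$ small, a rotation by at most $C\sqrt{\cE(\cV)}$ achieves $\cE(\cV_{0,\lambda'})\le\sqrt{\lambda'}\,\cE(\cV)$. The hypothesis is preserved, since $V$ is close to $|P|$. Iterating and summing the rotations proves the proposition.
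\end{proof}

\section{Vanishing of the wetted region}\label{sec:vanish}

Proposition \ref{prop:decay} gives decay only at the origin. Nearby points may have smaller density, and Example \ref{ex} shows what can then happen. This section proves that it does not happen for our choice of $c_0$.

\begin{theorem}\label{thm:vanish}
Let $c_0\notin\{0,\frac{\sqrt3}2\}$. There is $\varepsilon=\varepsilon(n,c_0)>0$ such that, under the $(c_0,\varepsilon)$-hypothesis, $\Hn(U\cap B_{1/20})=0$ and all points of $\spt V\cap\Pi\cap B_{1/20}$ are regular.
\end{theorem}

We put $p=\frac{2n}{n+1}$ and $\kappa=\frac1{100n^2}$. The other constants are chosen in this order: $\epsilon_1=\epsilon_1(n)$; the constants $\eta_0,\beta,K$ of Lemma \ref{lem:struct}; and small numbers $\delta$, $m_0$, $\varepsilon$. The letter $C$ denotes constants independent of $\delta$, $m_0$ and $\varepsilon$.

\subsection{The graph and its equation}
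Rotate as in Proposition \ref{prop:decay}. Then $\spt V\cup U$ lies in $\{|z|\le|x|\}$ within $B_3$, and so $\eta_0\ell(y)^n\le C\varepsilon(|y|+\ell(y))^{n+1/2}$. Define the following subsets of $\R^n$:
\[
\cB=\bigcup_{|y|\le1}D_{\ell(y)}(0,y),\qquad\cB^*=\bigcup_{|y|\le1}D_{2\ell(y)}(0,y),\qquad G=\{x_1>0\}\setminus\cB .
\]
For $\varepsilon$ small we have
\begin{equation}\label{eq:apriori}
|\cB^*\cap D_R|\le m_0R^{n+\frac1{2n}}\qquad\text{for }R\le\tfrac18 .
\end{equation}
Our aim is to show that $\cB^*\cap D_{1/20}=\emptyset$.

If $x=(x_1,y)\in G$, then $x_1\ge\ell(y)$. By Lemma \ref{lem:struct}, $V$ is the graph of a function $u$ over $G\cap D_{1/8}$, and $u$ is $8\epsilon_1$-Lipschitz. To see the latter, use (ii) with $r=2x_1$ when $|x-x'|\le x_1/2$, and (i) with $r=4|x-x'|$ otherwise. Extend $u$ to $\R^n$, even in $x_1$, with the same Lipschitz constant. By (i), neither $V$ nor $U$ has mass over $\{x_1=0\}\setminus\cB$.

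Let $\fm$ be the projection to $\R^n$ of the part of $\|V\|+\Hn\llcorner U$ over $\cB$, and let $\varrho=\dist(\cdot,\R^n\setminus\cB^*)$. If $x\in D_{\ell(y)}(0,y)$, then $\varrho(x)\ge\ell(y)$. So (i) gives, for $x\in\cB\cap D_{1/9}$,
\[
\fm(D_{\varrho(x)}(x))\le C\varrho(x)^n,\qquad|z-u(x)|\le C\varrho(x)\ \text{ for }(x,z)\in\spt V\cup U .
\]
Let $\cS h(x)$ be the mean of $h$ on $D_{\varrho(x)/4}(x)$, with $\cS h=h$ outside $\cB^*$. Since $\varrho$ is $1$-Lipschitz, Fubini's theorem gives, for $h\ge0$,
\begin{equation}\label{eq:S}
\int\cS h\,d\fm+\int_{\cB^*}\cS h\le C\int_{\cB^*}h,\qquad\text{and also}\qquad|\nabla\cS\eta|\le2\,\cS|\nabla\eta| .
\end{equation}

Let $L(x,z,\mathbf p)$ be the $g$-area integrand for graphs. Put $\cL(x,\mathbf p)=L(x,u(x),\mathbf p)$ and $A=\cL_{\mathbf p}$, and extend them by reflection in $\{x_1=0\}$. Since $g_{1j}=\delta_{1j}$ on $\Pi$, the extension is Lipschitz in $x$. Both $\cL-\sqrt{1+|\mathbf p|^2}$ and $\cL_x$ are $O(\mu)$ in $C^3(|\mathbf p|\le1)$.

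Consider a field $\varphi=(\xi(x),\varphi_z(x,z))$, and put $\eta(x)=\varphi_z(x,u(x))$. Since $\boldsymbol H$ is normal, the part of $V$ over $G$ contributes $\int_GI_{f_0}(\xi,\eta)\,dx$ to \eqref{eq:def}, where $|f_0|\le C\mu$ and
\[
I_f(\xi,\eta)=\cL\dv\xi+\cL_x\cdot\xi+A\cdot(\nabla\eta-D\xi^T\nabla u)+f\,(\eta-\xi\cdot\nabla u).
\]
Here $\cL$ and $A$ are evaluated at $(x,\nabla u)$. Take $\varphi=(\cS\eta)e_z$ and use \eqref{eq:S}. For even $\eta\in W^{1,1}_0(D_{1/10})$ we obtain
\begin{equation}\label{eq:outer}
\Big|\int_GI_{f_0}(0,\eta)\Big|\le C\int_{\cB^*}(|\nabla\eta|+\mu|\eta|).
\end{equation}
By the Hahn--Banach theorem there are reflection symmetric $f$ and $F$ with
\[
\dv A(x,\nabla u)=f+\dv F\ \text{ in }D_{1/10},\qquad|f|\le C\mu,\qquad|F|\le C1_{\cB^*},
\]
and $f=f_0$ on $G\setminus\cB^*$.

\subsection{Comparison solutions}
With a small $\alpha=\alpha(n)>0$, put
\[
m_{j+1}=m_j^{1+\frac1{8n}},\qquad d_j=|\log m_j|^{-\alpha},\qquad t_0=\tfrac1{10},\qquad t_{j+1}=t_j-3d_j .
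\]
If $m_0$ is small, then $t_j\ge\frac1{20}$ for all $j$. We will prove by induction that
\begin{equation}\label{eq:ind}
|\cB^*\cap D_R|\le m_jR^n\qquad\text{for all }R\le t_j .
\end{equation}
For $j=0$ this follows from \eqref{eq:apriori}. Assume it up to $j$, and drop the index $j$.

Modify $A$ for $|\mathbf p|>8\epsilon_1$, and extend it in $x$, so that $|A_{\mathbf p}-\mathrm{Id}|\le C(n)\epsilon_1$ and $|A_x|\le C\mu$ everywhere. The operator $\nabla\Delta^{-1}\dv$ is bounded on $L^2(\R^n)$. It is also bounded on $L^2$ and $L^p$ with the $A_1$ weight $|x|^{\kappa-n}$ \cite[Chapter V]{Ste}. If $\epsilon_1$ is small, the contraction principle therefore gives an even solution $w=w_j$ of
\begin{equation}\label{eq:w}
\dv\big(A(x,\nabla u)-A(x,\nabla u-\nabla w)\big)=\dv(F1_{D_t})\qquad\text{in }\R^n .
\end{equation}
Its gradient $q=\nabla w$ satisfies
\[
\int|q|^2+\int(|q|^2+|q|^p)|x|^{\kappa-n}\le Cm .
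\]
By the Sobolev--Poincar\'e inequality, the means of $w$ on $D_R$ converge as $R\to0$. We normalize the limit to be $0$. Then
\begin{equation}\label{eq:wbounds}
\int_{D_R}|q|^2\le CR^{n-\kappa}m,\qquad\int_{D_R}w^2\le CR^{n+2}(R^{-\kappa}m)^{1+\frac1n}.
\end{equation}
Testing \eqref{eq:w} with $hw$, where $h\ge0$ is Lipschitz and supported in $D_t$, gives
\begin{equation}\label{eq:wcacc}
\int h|q|^2\le C\int_{\cB^*}h+C\int|\nabla h||w|\,(|q|+1_{\cB^*}).
\end{equation}
The function $v=v_j=u-w$ solves $\dv A(x,\nabla v)=f$ in $D_t$. Put $N=\kappa|\log m|$.

\begin{lemma}\label{lem:v}
In $D_{t-d}$ we have $|\nabla v|\le\delta$, and
\[
\int_{D_{t-d}}(|D^2v|-\delta N)_+\le m^{4n^2+3}.
\]
\end{lemma}

\begin{proof}
Difference quotients give $v\in W^{2,2}_{\rm loc}$ and $a^{ik}v_{ik}=O(\mu)$, where $a=A_{\mathbf p}(x,\nabla v)$ is close to the identity. The Calder\'on--Zygmund estimate bounds the $W^{2,4n}$ norm of $\nabla v$'s primitive $v-\bar v$ in $D_{t-d/2}$ by $Cd^{-C}$, where $\bar v$ is the mean of $v$. So $\nabla v$ and $a$ have $C^{3/4}$ norm at most $Cd^{-C}$ there. The exponents depend only on $n$.

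If $\varepsilon\le m_0$, then $\|\nabla v_0\|_{L^2(D_{t_0})}\le Cm_0^{1/2}$. Also $\|\nabla(v_i-v_{i-1})\|_{L^2}\le Cm_{i-1}^{1/2}$ for $i\le j$. Interpolating with the H\"older bounds, we get
\[
\sup_{D_{t-d}}|\nabla v_j|\le C\sum_{i\le j}d_i^{-C}m_i^{1/C}\le\delta
\]
for $m_0$ small.

Freeze the coefficients at a point $x_0\in D_{t-3d/4}$. The function $a^{ik}(x_0)v_{ik}$ has quadratic mean at most $C\mu+Cd^{-C}R^{1/2}$ on $D_R(x_0)$, for $R\le d/4$. By Campanato's iteration, the mean oscillation of $D^2v$ on $D_R(x_0)$ obeys the same bound. Let $\delta'>0$ be small, and assume $C\mu\le\delta'/2$. On balls of radius $(d\delta')^C$, the function $D^2v$ then has $BMO$ norm at most $\delta'$ and mean at most $(d\delta')^{-C}$. If $\alpha$ and then $m_0$ are small, this mean is at most $\delta N/2$. The John--Nirenberg inequality bounds the integral in the lemma by $C\exp(-\delta N/C\delta')$. It remains to choose $\delta'$ small in terms of $\delta$ and $n$.
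\end{proof}

\subsection{The inductive step}
Let $r=|x|$, $s=t-2d$ and $\rho=m^{4n}$. Let $\zeta$ be a smooth function with $0\le\zeta\le1$, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Define
\[
\phi=\zeta(r/\rho)\,r^{-n-\kappa}e^{-Nr}(s-r)_+^4,\qquad b=-r\phi'-n\phi,\qquad a=\phi+b,\qquad\xi=\phi\,x+b\,x_1e_1,
\]
\[
W=\Big(\kappa+Nr+\frac{4r}{s-r}\Big)\phi,\qquad W^*=N^3r^{-n-\kappa}1_{\{\rho/2\le r\le t-d\}} .
\]
We have $b=W$ for $r\ge2\rho$, and $|a|+|b|+W+r|\nabla(a,b,W)|\le CW^*$ everywhere. Also
\[
D\xi=\phi\,\mathrm{Id}+\frac{\phi'}r\,x\otimes x+b\,e_1\otimes e_1+\frac{x_1b'}r\,e_1\otimes x,\qquad\dv\xi=\frac{x_1^2b'}r .
\]
For $r\ge2\rho$ we have $\phi'\le0$. Hence, for such $r$ and every $e=(e',e_y)\in\R\times\R^{n-1}$,
\begin{equation}\label{eq:pos}
\begin{gathered}
a|e|^2-e\cdot D\xi\,e\ge W|e_y|^2-CW^*\frac{|x_1|}r|e|^2,\qquad|\dv\xi|\le CW^*\frac{|x_1|}r,\\
|a|+|D\xi|+N|\xi|\le CW+CW^*\frac{|x_1|}r .
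\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 1: negligible terms.}
Call a quantity \emph{negligible} if it is $O(m^{1+\frac1{4n}})$. Since $\rho^{-3\kappa}\le m^{-\frac1{8n}}$, any quantity bounded by $\rho^{-3\kappa}m^{1+\frac1{2n}}$ times a power of $|\log m|$ is negligible.

A ball contained in $\cB^*$ and containing a point $x\in D_{t-d}$ has radius at most $C|x|m^{1/n}$. This follows from \eqref{eq:ind} and $m^{1/n}\ll d$. In particular $|x_1|+\varrho\le Crm^{1/n}$ on $\cB^*\cap D_{t-d}$. We claim that the integrals
\[
\int W^*\frac{|w|}r(|q|+1_{\cB^*}),\qquad\int_{\cB^*}W^*\frac{|x_1|+\varrho}r,\qquad\int_{D_s\setminus D_\rho}W^*\frac{|x_1|}r|q|^2,
\]
\[
\rho^{-n-\kappa}\int_{D_{2\rho}}(|q|^2+1_{\cB^*})
\]
are negligible. For the first, use the Cauchy--Schwarz inequality on dyadic annuli with \eqref{eq:wbounds} and \eqref{eq:ind}. For the second, use \eqref{eq:ind}. For the third, use \eqref{eq:wcacc} with $h=|x_1|r^{-n-\kappa-1}$ times a cutoff. For the fourth, use \eqref{eq:wcacc} with a cutoff of $D_{2\rho}$, and note that $|\cB^*\cap D_{4\rho}|\le Cm^2\rho^n$ by \eqref{eq:apriori}.

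In $D_{t-d}$ the function $w$ is $1$-Lipschitz. So $|z-v|\le\cS|w|+C\varrho$ on the part of $\spt V\cup U$ over $\cB\cap D_s$, and $W\le\cS W+C\varrho W^*/r$ there. By \eqref{eq:S}, the analogues of the integrals over $\cB^*$ above remain negligible when they are taken with respect to $\|V\|+\Hn\llcorner U$ over $\cB\cap D_s$, with $z-v$ in place of $w$. Using \eqref{eq:S} and \eqref{eq:wcacc} once more, we get
\begin{equation}\label{eq:absorb}
\int W\,d\fm+\int W|q|^2\le C\int_{\cB^*}W+\text{negligible}.
\end{equation}
Finally, $\int|\xi|(|D^2v|-\delta N)_+$ is negligible by Lemma \ref{lem:v}, since $|\xi|\le CN\rho^{-n}$.

\medskip\noindent\emph{Step 2: the first variation relative to $v$.}
Put
\[
\cL_0(x)=\cL(x,\nabla v),\qquad A_0(x)=A(x,\nabla v),\qquad\cR(x,q)=\cL(x,\nabla v+q)-\cL_0-A_0\cdot q .
\]
Then $\dv A_0=f$ and $|A_0|\le C\delta$ in $D_s$, and
\[
|\cR|\le C|q|^2,\qquad\cR_q=\frac q{\sqrt{1+|q|^2}}+O(\delta|q|),\qquad|\cR_x|\le C(\mu+|D^2v|)|q|^2 .
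\]
For $\eta=\xi\cdot\nabla v+aw$ we have $\nabla\eta-D\xi^T\nabla u=D^2v\,\xi+\nabla(aw)-D\xi^Tq$. Differentiating $\cL(x,\nabla v+q)=\cL_0+A_0\cdot q+\cR$ in $x$ at fixed $q$, we find $I_f(\xi,\eta)=\mathcal Q+\mathcal N$, where
\begin{align*}
\mathcal Q&=\cR\dv\xi+\cR_q\cdot\big(\nabla(aw)-D\xi^Tq\big)+\cR_x\cdot\xi,\\
\mathcal N&=\dv(\cL_0\xi+awA_0)+\partial_kw\;\partial_i(\xi^iA_0^k-A_0^i\xi^k).
\end{align*}
The function $\mathcal N$ is even and has integral zero over $\R^n$. Hence $|\int_G\mathcal N|\le\int_{\cB}|\mathcal N|$, and
\[
|\mathcal N|\le C|\dv\xi|+C\delta(|a|+|D\xi|)+C(|a|+|\nabla a|)|w|+C(\mu+|D^2v|)|\xi| .
\]

Now test \eqref{eq:def} with the tangential $C^1$ field $\varphi=(\xi,\,a(z-v))$, and add \eqref{eq:outer} for the function $\xi\cdot\nabla v$. The total contribution of $G$ is $\int_GI_{f_0}(\xi,\eta)$. On $U$ we have $x_1=0$, and so
\[
\dv_\Pi\varphi=(n-1)\phi+r\phi'+a=0 .
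\]
On the part of $V$ over $\cB$,
\[
\dv_S\varphi=\dv\xi+a|\nu_x|^2-\nu_x\cdot D\xi\,\nu_x+O\big(\delta|a|+|\nabla a||z-v|\big).
\]
On $G$,
\[
\mathcal Q=\frac{a|q|^2-q\cdot D\xi\,q}{\sqrt{1+|q|^2}}+O\Big(\big(|\dv\xi|+\delta|a|+\delta|D\xi|+(\mu+|D^2v|)|\xi|\big)|q|^2+|\nabla a||w||q|\Big).
\]
There are three further errors. The metric, $Dc$ and $\boldsymbol H$ contribute $C\mu(|\varphi|+|D\varphi|)$ over $\cB$. Inequality \eqref{eq:outer} contributes $C(\delta|D\xi|+(\mu+|D^2v|)|\xi|)$ on $\cB^*$. Replacing $f_0$ by $f$ contributes $C\mu(|aw|+|\xi|)$ on $\cB^*$.

Write $|D^2v|\le\delta N+(|D^2v|-\delta N)_+$, and assume $\mu\le\delta$. By \eqref{eq:pos} and Step 1, every error is bounded by a negligible term plus $C\delta$ times the left side of \eqref{eq:absorb} or $C\delta\int_{\cB^*}W$. The whole contribution of $\{r\le2\rho\}$ is negligible. Therefore
\begin{equation}\label{eq:key}
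\int_GW|q_y|^2\,dx+\int_{\cB\times(-1,1)}W|\nu_y|^2\,dV\le C\delta\int_{\cB^*}W+\text{negligible}.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
Consider the balls $D_{K\ell(y)}(0,y)$ for which $D_{2\ell(y)}(0,y)$ meets $\spt W$. Choose a disjoint family among them whose fivefold enlargements cover the rest. Over $G$ we have $|\nu_y|^2\le2|q_y|^2+2\delta^2$. If $\delta$ is small in terms of $\beta$ and $K$, Lemma \ref{lem:struct}(iii) gives, for each ball $D$ of the family,
\[
\ell^n\le C\int_{G\cap D}|q_y|^2\,dx+C\int_{(\cB\cap D)\times(-1,1)}|\nu_y|^2\,dV .
\]
On the enlarged ball, $W$ oscillates by at most $C\ell W^*/r\le Cm^{1/n}W^*$. These oscillations have a negligible total effect, because the balls $D_{\ell(y)}(0,y)$ are disjoint subsets of $\cB^*$. Summing, we see that $\int_{\cB^*}W$ is at most $C$ times the left side of \eqref{eq:key}, up to a negligible term. Fix $\delta$ small. Then \eqref{eq:key} shows that $\int_{\cB^*}W$ is negligible.

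For $2\rho\le r\le t-3d$ we have $W\ge\kappa m^\kappa d^4r^{-n}$. Using \eqref{eq:apriori} inside $D_{2\rho}$, we obtain, for all $R\le t-3d$,
\[
R^{-n}|\cB^*\cap D_R|\le Cd^{-4}m^{1+\frac1{4n}-\kappa}+Cm^2\le m^{1+\frac1{8n}} .
\]
This is \eqref{eq:ind} for $j+1$.

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
By \eqref{eq:ind}, the open set $\cB^*\cap D_{1/20}$ has measure zero, so it is empty. Over $D_{1/20}$, the set $U$ is therefore null and $V$ is the graph of $u$, which solves $\dv A(x,\nabla u)=f$. As in Lemma \ref{lem:v}, $\nabla u$ is H\"older continuous. The coefficients of the equation in nondivergence form are then continuous, so $u\in W^{2,r}_{\rm loc}$ for all $r<\infty$. Since $u$ is even, its graph meets $\Pi$ orthogonally.
\end{proof}

\begin{corollary}\label{cor:nonzero}
Theorem \ref{thm:precise} holds when $c(0)\ne0$.
\end{corollary}

\begin{proof}
If the cone is capillary, use Theorem \ref{thm:DEGL}. If it is orthogonal, flip and rotate so that it is $(|P|,\emptyset)$. Then $\Theta(0)=\frac12$ and $c(0)\ne\frac{\sqrt3}2$. The rescalings that converge to this cone eventually satisfy the $(c(0),\varepsilon)$-hypothesis, so Theorem \ref{thm:vanish} applies.
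\end{proof}

\section{Angles close to $\frac\pi2$}\label{sec:free}

The constants in Theorems \ref{thm:DEGL} and \ref{thm:vanish} may degenerate as $c\to0$. We now prove a statement that is uniform in this limit.

\begin{lemma}\label{lem:lip}
Let $\cV$ be $\mu$-stationary. Suppose that in $D_1\times(-1,1)$, $V$ is the multiplicity-one graph over $D_1\cap\{x_1\ge0\}$ of a function $u$ with $|u|\le\frac12$ and small Lipschitz constant. Then its boundary points are regular, and $\|u\|_{C^{1,1/2}(D_{1/2}\cap\{x_1\ge0\})}\le C(n)$.
\end{lemma}

\begin{proof}
The boundary of the graph divides $\Pi$ into two Lipschitz domains. On each of them $D(c1_U)=1_UDc$, so $c1_U$ is Lipschitz there. Testing with $\eta(x)e_z$, cut off in $z$, gives
\[
\int_{\{x_1>0\}}\big(A(x,\nabla u)\cdot\nabla\eta+f\eta\big)=\int_{\{x_1=0\}}k\,\eta .
\]
Here $A$ is as in Section \ref{sec:vanish} and $f$ is bounded. The function $k$ is the difference of the two traces of $c1_U\sqrt{\det g}$, and is Lipschitz. The $C^{1,\gamma}$ estimates for the conormal problem \cite{GG,Lie} apply for every $\gamma<1$. The jump of $c1_U$ is $0$ or $\pm c$, which gives the contact angle.
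\end{proof}

\begin{proposition}\label{prop:free}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. If $\cV$ is $\varepsilon_0$-stationary in $B_4$, $|c|\le\varepsilon_0$, $\Theta(0,4)\le\frac12+\varepsilon_0$ and $0\in\spt V$, then the origin is regular.
\end{proposition}

\begin{proof}
Fix small constants $\varepsilon_0\ll\delta\ll\delta_1$. By reflection and monotonicity, every limit of such quadruples as $\varepsilon_0\to0$ is an orthogonal half-hyperplane. We rotate so that $V$ is close to $|P|$. By \eqref{eq:mono}, $\Theta(Z,r)\le\frac12+o(1)$ for all $Z\in\Pi\cap B_2$ and $r\le1$. The same argument, applied to rescalings, gives the following.
\begin{enumerate}
\item[(F)] If $Z\in\Pi\cap B_2$, $r\le1$ and $\spt V\cap B_r(Z)\ne\emptyset$, then $\cV_{Z,r}$ is $\delta$-close in $B_2$ to a multiplicity-one half-hyperplane orthogonal to $\Pi$. This holds both as varifolds and in Hausdorff distance.
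\end{enumerate}
So $V$ has no mass on $\Pi\cap B_2$, and by Allard's theorem it is a multiplicity-one $C^{1,1/2}$ hypersurface away from $\Pi$. Suppose that its tangent planes oscillate by at most $C\delta_1$ in some ball. Applying (F) at the scale of each pair of points, we see that, in a smaller concentric ball, $V$ is a $C\delta_1$-Lipschitz graph over a disc or half-disc. Lemma \ref{lem:lip} then applies at its boundary points.

Let $\mathcal Z$ be the union of $\partial B_1$ and the set of singular boundary points. For $X\in\spt V\cap B_1\setminus\mathcal Z$, let $\varrho(X)$ be the largest radius on which the tangent planes oscillate by at most $\delta_1$. We claim that
\begin{equation}\label{eq:pick}
\varrho(X)\ge\tfrac1{10}\dist(X,\mathcal Z).
\end{equation}
We argue by point selection, as in \cite{Whi05}. If the claim fails, there is a closed ball $B$ disjoint from $\mathcal Z$ on which $\varrho/\dist(\cdot,\partial B)$ has minimum less than $\frac1{10}$. Let $X$ be a minimum point. Then $\varrho\ge\varrho(X)/2$ on $B_{5\varrho(X)}(X)$. By Lemma \ref{lem:lip} and interior estimates, $V$ has scale-invariant $C^{1,1/2}$ bounds in $B_{4\varrho(X)}(X)$. For $\delta$ small, (F) then shows that the oscillation in $B_{2\varrho(X)}(X)$ is less than $\delta_1$. This contradiction proves \eqref{eq:pick}.

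We deduce the following criterion.
\begin{enumerate}
\item[(R)] Suppose that, at every singular point in $B_1$, the half-hyperplanes in (F) are within the angle $\delta_1$ of $P$ at all scales. Then the origin is regular.
\end{enumerate}
Indeed, suppose the origin is singular. For $X\in\spt V\setminus\mathcal Z$ near the origin, apply (F) at a nearest singular point, at the scale $2\dist(X,\mathcal Z)$. With \eqref{eq:pick}, this shows that the tangent plane at $X$ is within $C\delta_1$ of $P$. So $V$ is a Lipschitz graph near the origin, and Lemma \ref{lem:lip} gives a contradiction.

We now use induction on $n$. Suppose first that $\cV$ is a stationary cone with $c\ne0$. A tangent cone at $Z\in\spt V\cap\Pi\setminus\{0\}$ splits off a line and has density $\Theta(Z)\le\frac12+\varepsilon_0$. If $n\ge3$, it is a half-hyperplane by the inductive hypothesis. If $n=2$, its cross-section consists of a single ray by the density bound. By Corollary \ref{cor:nonzero}, $Z$ is regular. Since $V$ is a cone close to $|P|$, criterion (R) applies. So $V$ is a half-hyperplane.

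For general $\cV$, decrease $\varepsilon_0$. At a point $Z\in\spt V\cap\Pi\cap B_1$ with $c(Z)\ne0$, the tangent cones are half-hyperplanes by the previous paragraph. So $Z$ is regular by Corollary \ref{cor:nonzero}. At a point with $c(Z)=0$ we have $\Theta(Z)\ge\frac12$ by Corollary \ref{cor:cone}. Thus $\cV_{Z,1/4}$ satisfies the $(0,\varepsilon)$-hypothesis with $\varepsilon$ small. Proposition \ref{prop:decay} then verifies the assumption of (R).
\end{proof}

\section{The size of the contact line}\label{sec:contact}

To apply Theorem \ref{thm:vanish} under a density bound alone, we need to produce a point where $\Theta\ge\frac12$.

\begin{proposition}\label{prop:good}
Let $\cV_k$ be stationary in $B_4$, with $c_k\to c_0\in(0,\frac{\sqrt3}2)$, and suppose $(V_k,U_k)\to(|P|,\emptyset)$. Then, for large $k$, $\cV_k$ has a point $Z\in\Pi\cap B_3$ with $\Theta(Z)\ge\frac12$.
\end{proposition}

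\begin{proof}
Suppose not, and drop the index $k$. Write $c=\cos\theta$ and
\[
Q=\{0\le x_1\le1,\ |y|\le1,\ |z|\le1\}.
\]
There is $\epsilon=\epsilon_k\to0$ such that $(\spt V\cup U)\cap B_3\subset\{|z|\le\epsilon\}$, and $V$ is a graph over all of $\{\epsilon\le x_1\le1,\ |y|\le1\}$. Fix a smooth function $\phi(y)\ge0$, supported in $\{|y|<1\}$, with $\int\phi=1$.

\medskip\noindent\emph{Step 1: the flux.}
We claim that $\sigma\ge\sin\theta\,|D1_U|$. At $|D1_U|$-almost every point, a tangent cone has $U$ equal to a half-space of $\Pi$ with edge $L$, and $\sigma=\lambda\mathcal H^{n-1}\llcorner L$, where $\lambda=d\sigma/d|D1_U|$. Blow up successively at $n-1$ independent points of $L$. This preserves $U$ and $\sigma$, does not increase $\Theta$, and yields a cone invariant along $L$. If this cone has $j$ sheets, then $\frac j2-\frac c2<\frac12$, so $j=1$. It is therefore capillary, and $\lambda=\sin\theta$. This proves the claim.

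Since $\int\phi\,d\sigma=-\delta V(\phi\,\chi(x_1)e_1)\to1$ for a cutoff $\chi$, and since $\sin\theta$ tends to a limit larger than $\frac12$, there is $\beta_0>0$ independent of $k$ with
\[
\int\phi\,d|D1_U|\le2-2\beta_0 .
\]

\medskip\noindent\emph{Step 2: covering the contact set.}
Let $\Gamma=\spt V\cap\Pi\cap Q$. There is $\beta'>0$ with $\Hn(U\cap B_r(Z))\ge\beta'r^n$ for all $Z\in\Gamma$ and all small $r$. Otherwise there are $Z_i\in\Gamma$ and $r_i\to0$ such that $\cV_{Z_i,r_i}$ converges in $B_1$ to a quadruple with $U=\emptyset$ and $0\in\spt V$. By reflection, $\liminf\Theta(Z_i,r_i)\ge\frac12$. By \eqref{eq:mono}, a limit point of the $Z_i$ then has $\Theta\ge\frac12$, contrary to our assumption.

So the mollifications $1_U*\rho_r$ exceed a fixed number $\beta''\in(0,1)$ on $\Gamma$ for small $r$. Put $f_0=\min\{1,\ 1_U*\rho_r/\beta''\}$. By the coarea formula and the lower semicontinuity of perimeter, $\int\phi|\nabla f_0|\to\int\phi\,d|D1_U|$ as $r\to0$. We fix $r$ so small that $f_0=1$ near $\Gamma$, $f_0=0$ for $|z|\ge2\epsilon$, and
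\[
\int_\Pi\phi|\nabla f_0|\le2-\beta_0 .
\]
We regard $f_0$ as a function independent of $x_1$.

\medskip\noindent\emph{Step 3: an obstacle problem.}
Let $d$ be the distance to $\spt V$. Choose $h\in(0,\epsilon)$ such that $f_0=1$ on $Q\cap\{x_1\le4h,\ d\le2h\}$ and $h\int_{\Pi\cap Q}|\nabla f_0|\le\epsilon$. Put $\psi=\min\{1,(2-d/h)_+\}$. Let $\mathcal A$ be the class of Lipschitz functions $f$ on $Q$ with
\[
\psi\le f\le1,\qquad f=f_0\ \text{ for }x_1\le3h,\qquad f=0\ \text{ for }|z|\ge4\epsilon .
\]
Let $T(f)=\int_Q|\nabla f|$. Interpolating on $3h\le x_1\le4h$ between $f_0$ and $\min\{1,(4-|z|/\epsilon)_+\}$ gives $\inf_{\mathcal A}T\le2\omega_{n-1}+C\epsilon$. On the other hand, every $f\in\mathcal A$ has $\int|\partial_zf|\,dz\ge2$ on each line with $x_1\ge\epsilon$. So if $T(f)\le\inf_{\mathcal A}T+\epsilon$, then
\[
\int_Q\phi|\nabla f|\ge2-C\epsilon,\qquad\int_Q|\partial_1f|\le C\sqrt\epsilon .
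\]

Extend such an $f$ by $f_0$ to $\{x_1<0\}$, and put $f_t(X)=f\big(X-t(1-x_1)\phi(y)e_1\big)$. A change of variables gives
\[
T(f_t)\le T(f)+t\Big(\int_\Pi\phi|\nabla f_0|-\int_Q\phi|\nabla f|+C\int_Q|\partial_1f|\Big)+Ct^2\le T(f)-\tfrac12\beta_0t .
\]
This holds for large $k$ and for a small $t>0$ that does not depend on $f$. We also require $t\sup\phi\le h/2$.

The function $\zeta=(\psi-f_t)_+$ vanishes on $\partial Q$ and is supported in $\{\frac h2\le d\le2h,\ x_1\ge3h\}$. By Lemma \ref{lem:dist}, $\int\nabla d\cdot\nabla\zeta\ge0$. Hence
\[
T(\min\{f_t,\psi\})\ge-\int_Q\nabla d\cdot\nabla(\psi-\zeta)\ge T(\psi).
\]
Since $T(\max\{f_t,\psi\})+T(\min\{f_t,\psi\})=T(f_t)+T(\psi)$, we obtain
\[
T(\max\{f_t,\psi\})\le T(f)-\tfrac12\beta_0t .
\]
But $\max\{f_t,\psi\}\in\mathcal A$. This is a contradiction when $T(f)$ is close enough to the infimum.
\end{proof}

\section{Proof of Main Results}\label{sec:proofs}

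\begin{proof}[Proof of Theorem \ref{thm:precise}]
If $c(0)\ne0$, use Corollary \ref{cor:nonzero}. If $c(0)=0$, then $\Theta(0)=\frac12$, and Proposition \ref{prop:free} applies to $\cV_{0,r}$ for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first variation is bounded by Proposition \ref{prop:fv}. The number $\Theta_*(X)$ is the least value of $\|V'\|(B_1)/\omega_n$ among the tangent cones $V'$ at $X$. So (a) follows from Corollary \ref{cor:cone}. Exceptional cones occur only for $\theta(X)\in\{\frac\pi6,\frac{5\pi}6\}$, so (b) follows from Theorem \ref{thm:precise}. Part (c) is Example \ref{ex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose the theorem fails in one of the three cases. Then there are singular points, of possibly different varifolds, whose lower densities tend to $\frac12$. Choose tangent cones $\cV_k$ that realize these lower densities. By Theorem \ref{thm:precise}, no $\cV_k$ is a nonexceptional half-hyperplane. A subsequence converges to a stationary cone with $c_k\to c_0\in(-1,1)$. By Corollary \ref{cor:cone}, the limit is a multiplicity-one half-hyperplane.

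It suffices to show that the origin is regular for $\cV_k$ when $k$ is large, and that the limit is not exceptional. Indeed, $\cV_k$ is then a nonexceptional half-hyperplane. If $c_0=0$, use Proposition \ref{prop:free}. If the limit is capillary, use Theorem \ref{thm:DEGL}. In the remaining case, flip and rotate so that the limit is $(|P|,\emptyset)$, with $c_0\ne0$.

(a) Here $|c_0|<\frac{\sqrt3}2$. If $c_0<0$, then $\cV_k$ has $\Theta(0)\ge\frac12$ by Corollary \ref{cor:cone}. If $c_0>0$, the same follows from Proposition \ref{prop:good}, because the density of a cone is largest at its vertex. Theorem \ref{thm:vanish} now shows that the origin is regular.

(b) This case does not occur. By a diagonal argument, $(|P|,\emptyset)$ is a limit of pairs $(V_j,U_j)$ induced by sets $E_j$ of finite perimeter. By Allard's theorem, $V_j$ is a single graph away from $\Pi$, and $1_{E_j}$ jumps across it. So a subsequence of $E_j$ converges to one side of $P$. Locally, for almost every $t$, the $L^1$ distance between $1_{U_j}$ and $1_{E_j}(t,\cdot)$ is at most $C\|V_j\|(\{x_1\le t\})$. So $U_j$ converges to a half-space of $\Pi$, a contradiction.

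(c) Here $c_0\ne\frac{\sqrt3}2$, and Lemma \ref{lem:struct} applies to $\cV_k$. Suppose $\ell(y)>0$ for $y=1$ or $y=-1$. Since $X\cdot\nu=0$ on a cone, we have $|\nu_y|\le C(x_1+|z|)=o(1)$ in $C_{K\ell}(y)$. This contradicts parts (i) and (iii) of the lemma. So $\ell(\pm1)=0$, and the cone $U_k$ is null by part (i). Hence $\Theta(0)\ge\frac12$, and Theorem \ref{thm:vanish} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
We apply Almgren's stratification, in the form given in \cite{Whi97}, to the density $\Theta$ on $\partial\Omega$. Outside a set of dimension at most $n-2$, every point of $\spt V\cap\partial\Omega$ has a tangent cone invariant along an $(n-1)$-dimensional subspace of $\Pi$. Such a cone is a sum of half-hyperplanes. Both assumptions imply $\Theta^*(X)<1$, so there is exactly one of them. The cone is not exceptional under either assumption, since an exceptional cone has $\Theta+c_+=\frac{1+\sqrt3}2>1$. By Theorem \ref{thm:precise}, the point is regular.
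\end{proof}

\appendix
\section{Stationary networks in a half-plane}

Here $n=1$, the coordinates are $(x_1,z)$, and \emph{vertical} means parallel to $e_1$. By \cite{AA}, a stationary integral $1$-varifold in the open half-plane is a locally finite union of segments.

\begin{lemma}\label{lem:net}
Let $(V,U)$ be stationary in the half-plane, with constant $c\in(-1,1)\setminus\{0,\frac{\sqrt3}2\}$. Suppose that $U$ is bounded and has finite perimeter. Suppose also that, outside a bounded set, $V$ is a single multiplicity-one ray not parallel to $\Pi$. Then $U$ is null and $V$ is a vertical ray.
\end{lemma}

\begin{proof}
Let $(\mathsf t_1,\mathsf t_z)$ be the unit tangent of $V$. Testing with $f(x_1)e_z$ shows that the unbounded ray is vertical. Testing with $f(x_1)e_1$ and $f(z)e_z$ then gives, for almost all $h>0$ and $s\in\R$,
\begin{equation}\label{eq:flux}
\sum_{V\cap\{x_1=h\}}|\mathsf t_1|=1,\qquad\sum_{V\cap\{z=s\}}|\mathsf t_z|=c1_U(s).
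\end{equation}
The sums count multiplicity. If $c<0$ or $U$ is null, the lemma follows. So suppose that $c=\cos\theta>0$ and that $U$ is a nonempty finite union of intervals.

Every unit vector has $|\mathsf t_1|+|\mathsf t_z|\ge1$, and $1+c<2$. By \eqref{eq:flux}, a tangent cone of $V$ therefore has at most one ray, counted with multiplicity, in each closed quadrant. In particular, an interior vertex has at most four edges. Four unit vectors with sum zero form two opposite pairs, and two crossing lines again violate \eqref{eq:flux}. So all interior vertices are triple junctions with angles of $120^\circ$.

At the right endpoint of $U$, \eqref{eq:flux} shows that all rays of a tangent cone lie in one closed quadrant. So there is exactly one ray, and by stationarity it makes the angle $\theta$ with $\Pi$. By Allard's theorem in small annuli, $V$ contains a segment at this angle. Let $\Gamma$ be the component of $\spt V\cap\{x_1>0\}$ that contains this segment.

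By \eqref{eq:flux} there are no horizontal edges. Hence $x_1$ has no maximum on $\Gamma$, so $\Gamma$ is unbounded and contains the vertical ray. The directions of any two edges of $\Gamma$ differ by a multiple of $60^\circ$. Thus $\frac\pi2-\theta=\frac\pi3$, that is, $c=\frac{\sqrt3}2$. This value was excluded.
\end{proof}

\end{document}
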